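\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[center]{titlesec}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\ca}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\textbf{Remainder Terms of Optimal Order for Fractional Sobolev and Hardy-Littlewood-Sobolev Inequalities on the Heisenberg Group}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to absolute factors, the best stability constants of the fractional Sobolev and Hardy-Littlewood-Sobolev inequalities on the Heisenberg group, for every homogeneous dimension $Q$ and every order $0<s<Q$. The Sobolev constant lies between $s/(100Q)$ and $2s/Q$, and the Hardy-Littlewood-Sobolev constant is comparable to $s(Q-s)/Q^2$. The proof takes the second variation of a penalized functional, and uses no rearrangement, flow or concentration compactness. In the limit case $s=0$, we get a dimension-free stability for the logarithmic Sobolev inequality on the complex sphere. On $\bb{R}^d$, $d\ge2$, the same proof gives the constant $s/(230d)$ for all $0<s<d$.
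\end{abstract}

\section{Introduction}
In this paper, we ask how large a remainder term can be added to the sharp conformally-invariant Sobolev inequalities of Frank and Lieb \cite{fl} on the Heisenberg group $\bb{H}^n$. Liu and Zhang \cite{lz} showed that some positive multiple of the squared distance to the extremizers can be added. Their proof is by contradiction and gives no lower bound for the multiple.

On $\bb{R}^d$, for $0<s<d$ and $q=\frac{2d}{d-s}$, the corresponding estimate is
\begin{equation}\label{euc}
\norm{f}_{\dot H^{s/2}}^2-C_{sharp}\norm{f}_{L^q}^2\ge c(d,s)\dist^2(f,\ca{M}),
\end{equation}
where $\ca{M}$ consists of Lieb's extremizers \cite{lieb} and the distance is taken in $\dot H^{s/2}$. The question goes back to Brezis and Lieb \cite{bl}. Positivity of the best constant $c(d,s)$ is due to Bianchi and Egnell \cite{be} for $s=2$, and to Chen, Frank and Weth \cite{cfw} for all $s$. An expansion near $\ca{M}$ gives $c(d,s)\le\frac{2s}{d+2+s}$, and K\"onig \cite{ko} proved that this is strict for $d\ge2$. Using rearrangement flows, Dolbeault, Esteban, Figalli, Frank and Loss \cite{deffl} obtained $c(d,2)\gtrsim1/d$. Chen, Lu and Tang \cite{clt1,clt2} then obtained $c(d,s)\ge\beta_s/d$ with $\beta_s$ depending on $s$, and found the correct order as $s\to0$.

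On $\bb{H}^n$, of homogeneous dimension $Q=2n+2$, rearrangement is not available. Stability with an unspecified constant was proved by Loiudice \cite{lo} for $s=2$ and in \cite{lz} for all $s$. The closest quantitative result is that of Chen, Lu, Tang and Wang \cite{cltw}, who obtained a constant of order $1/Q$ for $s=2$ by the CR Yamabe flow. They left the other orders open, for lack of a suitable flow. At the endpoint $s=Q$, Chen and Lu \cite{cl} recently found the best stability constant of the Beckner-Onofri inequality of \cite{bfm}. We know of no earlier effective lower bound for any $s\in(0,Q)\setminus\{2\}$.

We prove the lower bound $s/(100Q)$ for all $n$ and $s$, which is within a factor $200$ of the best constant. We do not find its exact value. Such uniformity in both parameters appears to be new on $\bb{R}^d$ too.

We work on the sphere and in the dual form. Frank and Lieb \cite{fl,fl2} classified extremizers $g$ by summing the second variations along $(1+\e x_i)g$, where the $x_i$ are the coordinate functions. Their idea was recently adapted to the constrained Beckner inequality in \cite{glwy}. We apply it to a functional that already contains the remainder term. This requires differentiating the distance to the extremizers twice, which we do in an explicit neighborhood of them, and we take the penalty to be constant outside that neighborhood. The variations are uniformly smooth, so a minimizing sequence serves as well as a minimizer. The neighborhood shrinks only when $Q-s$ is small. There we add an elementary estimate in the spirit of Aubin's improvement under a center of mass condition \cite{au}.

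\section{Stability of Fractional Sobolev and Hardy-Littlewood-Sobolev Inequalities}
All inequalities are stated for real-valued functions.

\emph{The Heisenberg Group and the Sphere.}
Let $\bb{H}^n=\bb{C}^n\times\bb{R}$, $n\ge1$, with the law $(z,t)(z',t')=(z+z',t+t'+2\im z\cdot\overline{z'})$. For $0<s<Q$ put
\[
N=\frac Q2,\quad \alpha=\frac{Q-s}4,\quad\beta=\frac{Q+s}4,\quad\sigma=\frac sQ,\quad p=\frac N\beta,\quad q=\frac N\alpha.
\]
Thus $\alpha+\beta=N=n+1$, $p-1=\alpha/\beta$ and $2-p=\sigma N/\beta\ge\sigma$. Integrals and Lebesgue norms $|\cdot|_p$ on $\bb{S}^{2n+1}\subset\bb{C}^{N}$ always refer to the \emph{probability} surface measure. The Jacobians of the conformal (CR) transformations of the sphere are the functions
\begin{equation}\label{jac}
J_\xi(\zeta)=\Big(\frac{1-|\xi|^2}{|1-\xi\cdot\bar\zeta|^2}\Big)^N,\qquad|\xi|<1.
\end{equation}
We recall some facts from \cite{fl,bfm}. Define
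\begin{equation}\label{K}
Kg(\zeta)=\frac1{C_\alpha}\int\frac{g(\eta)\,d\eta}{|1-\zeta\cdot\bar\eta|^{2\alpha}},\qquad
C_\alpha=\int\frac{d\eta}{|1-\zeta\cdot\bar\eta|^{2\alpha}}.
\end{equation}
Here $C_\alpha={}_2F_1(\alpha,\alpha;N;1)\ge1$. On the space $\ca{H}_{j,k}$ of spherical harmonics of bidegree $(j,k)$, the operator $K$ has the eigenvalue
\[
\mu_{j,k}=\frac{(\alpha)_j(\alpha)_k}{(\beta)_j(\beta)_k},\qquad(a)_j=a(a+1)\cdots(a+j-1).
\]
Its inverse $\ca{A}_s$ is the intertwining operator of order $s$, normalized by $\ca{A}_s1=1$. Set $\norm{f}_*^2=\int f\ca{A}_sf$ and $\norm{g}_{-*}^2=\int gKg$, and let $H^*$ be the Hilbert space with norm $\norm{\cdot}_*$. The sharp fractional Sobolev (FS) and Hardy-Littlewood-Sobolev (HLS) inequalities of \cite{fl} are
\begin{equation}\label{sharp}
|f|_q\le\norm{f}_*,\qquad\norm{g}_{-*}\le|g|_p.
\end{equation}
Equality holds on $\ca{M}_*=\{cJ_\xi^{1/q}\}$ and $\ca{M}_{-*}=\{cJ_\xi^{1/p}\}$ respectively, where $c\in\bb{R}$ and $|\xi|<1$. Moreover $KJ_\xi^{1/p}=J_\xi^{1/q}$ and $\norm{J_\xi^{1/q}}_*=1$. A conformal transformation $\tau$ with Jacobian $J$ acts by $f\mapsto J^{1/q}f\circ\tau$ and $g\mapsto J^{1/p}g\circ\tau$. These actions preserve $\int fg$ and the four norms in \eqref{sharp}. They permute the $J_\xi^{1/q}$, and likewise the $J_\xi^{1/p}$, transitively.

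The Cayley transform carries each inequality in \eqref{sharp} to its sharp form on $\bb{H}^n$, and multiplies the deficit and the squared distance by the same number. Hence the best constants below are also the best constants on $\bb{H}^n$.

\emph{Fractional Sobolev Inequality.}
Let $\dist$ denote the distance in $H^*$. Our main result makes \cite[Theorem 2.1]{lz} quantitative.

\begin{thm}\label{t-fs}\emph{(Optimal order of stability for FS)}
For all $n\ge1$, $0<s<Q$ and $f\in H^*$,
\[
\norm{f}_*^2-|f|_q^2\ge\frac{s}{100\,Q}\dist^2(f,\ca{M}_*).
\]
The constant cannot be replaced by one larger than $\frac{2s}{Q+4+s}$.
\end{thm}
The upper bound is the local constant of \cite{lz}. The new assertion is the lower bound.

\emph{Hardy-Littlewood-Sobolev Inequality.}
For the $L^p$ distance $\dist_p$, the best constant degenerates at both ends of the range of $s$.

\begin{thm}\label{t-hls}\emph{(Optimal order of stability for HLS)}
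For all $n\ge1$, $0<s<Q$ and $g\in L^p$,
\[
|g|_p^2-\norm{g}_{-*}^2\ge\frac1{100}\,\frac{s(Q-s)}{Q(Q+s)}\dist_p^2(g,\ca{M}_{-*}).
\]
For every $n$ and $s$, this becomes false if $\frac1{100}$ is replaced by $5$.
\end{thm}

\emph{A Common Refinement.}
Both lower bounds come from one inequality.

\begin{thm}\label{t-ref}\emph{(Refined HLS)}
Let $m(g)=\sup_{|\xi|<1}|\int gJ_\xi^{1/q}|$. For all $n\ge1$, $0<s<Q$ and $g\in L^p$,
\begin{equation}\label{ref}
|g|_p^2-\norm{g}_{-*}^2\ge\frac{s}{99\,Q}\big(\norm{g}_{-*}^2-m(g)^2\big).
\end{equation}
\end{thm}

The method also applies to Euclidean spaces. We do not treat the quaternionic and octonionic groups.

\begin{thm}\label{t-euc}\emph{(For Euclidean spaces)}
Let $d\ge2$ and $0<s<d$. Then \eqref{euc} holds with the constant $\frac{s}{230\,d}$. The inequality of Theorem \ref{t-hls} holds on the round sphere $\bb{S}^d$, with $Q=d$ and with $230$ in place of $100$.
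\end{thm}

\section{Limit Case --- Logarithmic Sobolev Inequality}
Let $\ca{A}_0'$ be the derivative of $\ca{A}_s$ with respect to $\sigma$ at $\sigma=0$. Its eigenvalue on $\ca{H}_{j,k}$ is
\[
\sum_{i=0}^{j-1}\frac{N}{i+N/2}+\sum_{i=0}^{k-1}\frac{N}{i+N/2}.
\]
The sharp logarithmic Sobolev inequality of \cite{fl} says that the left side of \eqref{log} below is nonnegative. Since our constant is linear in $\sigma$, the remainder term survives the limit.

\begin{thm}\label{t-log}\emph{(Dimension-free stability for Log-Sobolev)}
For all $n\ge1$ and $0\not\equiv f\in L^2(\bb{S}^{2n+1})$ with $\int f\ca{A}_0'f<\infty$,
\begin{equation}\label{log}
\int f\ca{A}_0'f-\int f^2\log\frac{f^2}{|f|_2^2}\ge\frac1{100}\inf_{c\in\bb{R},\,|\xi|<1}|f-cJ_\xi^{1/2}|_2^2.
\end{equation}
\end{thm}
We do not pursue the other limit $s=Q$, where the best constant is known from \cite{cl}.

\section{Proof of Main Results}
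Let $x=(x_1,\dots,x_D)$, $D=2N$, be the real coordinates of $\zeta$, and let $\ip{\cdot,\cdot}$ be the scalar product of $\bb{R}^D$. We use the constants
\[
\nu=\frac{2\alpha\beta}D,\qquad\delta=\frac\nu{3\nu+1}<\frac13,\qquad\kappa^2=2+\frac1\nu=\frac{1-\delta}\delta,
\]
and, for $0\not\equiv g\in L^p$, the conformal invariants
\[
P=|g|_p^2,\qquad E=\norm{g}_{-*}^2,\qquad M=m(g)^2,\qquad\theta=1-M/E.
\]
Write $\Phi_g(\xi)=\int gJ_\xi^{1/q}$. This is the scalar product in $H^*$ of $Kg$ with the unit vector $J_\xi^{1/q}$, so
\begin{equation}\label{EM}
E-M=\dist^2(Kg,\ca{M}_*),\qquad0\le\theta\le1.
\end{equation}
Let $g_{j,k}$ be the component of $g$ in $\ca{H}_{j,k}$, and put $e_{j,k}=\mu_{j,k}|g_{j,k}|_2^2$. Then $e_{j,k}=e_{k,j}$, and $E=\sum e_{j,k}$ by density of polynomials. We set $E_+=E-(\int g)^2\ge E-M$.

We need two normalizations. Call $g$ \emph{centered} if $\int x|g|^p=0$. Every $g$ can be centered by a conformal action \cite[Appendix B]{fl}. Say that $g$ is \emph{in nearest position} if $\int g=m(g)$. As $|\xi|\to1$ we have $J_\xi^{1/q}\rightharpoonup0$ in $L^q$, so $|\Phi_g|$ attains its supremum. Hence a conformal action and a change of sign put any $g$ in nearest position. In that position $\nabla\Phi_g(0)=0$, which means $\int xg=0$, and $E_+=E-M$. Choosing the nearest point in the negative Sobolev norm, rather than in $L^p$, is also the approach of \cite{clt2}.

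\subsection{Estimates for the Variations}
The first lemma gives a neighborhood in which the nearest extremizer is unique and nondegenerate.

\begin{lem}\label{reach}\emph{(Separation of extremizers)}
The function $\omega(\xi)=\int J_\xi^{1/q}$ satisfies $0<\omega(\xi)\le(1-|\xi|^2)^\nu$ and $\omega(\xi)=1-\nu|\xi|^2+O(|\xi|^4)$. If $\int xg=0$, then
\[
\Big|\Phi_g(\xi)-\omega(\xi)\int g\Big|\le\kappa\sqrt{E_+}\,\big(1-\omega(\xi)\big),\qquad|\xi|<1.
\]
\end{lem}
\begin{proof}
Let $B$ be the part of $J_\xi^{1/q}$ of degree $j+k\ge2$. The left side equals $|\int gB|\le\sqrt{E_+}\norm{B}_*$, so we must show $\norm{B}_*\le\kappa(1-\omega)$. By rotation take $\xi=(r,0,\dots,0)$, and put $X=r^2$. The binomial series and $\int|\zeta_1|^{2i}=i!/(N)_i$ give
\begin{equation}\label{series}
\omega=(1-X)^\alpha F_0,\qquad\int x_1J_\xi^{1/q}=\frac{2\alpha r}D(1-X)^\alpha F_1,
\end{equation}
where
\[
F_0=\sum_{i\ge0}c_iX^i,\qquad F_1=\sum_{i\ge0}c_iu_iX^i,\qquad c_i=\frac{(\alpha)_i^2}{i!\,(N)_i},\qquad u_i=\frac{1+i/\alpha}{1+2i/D}.
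\]
The other first moments vanish by symmetry. Let $R=F_1/F_0$. The sequence $u_i$ increases from $u_0=1$, and $XR'(X)$ is the covariance of $i$ and $u_i$ for the probability weights $c_iX^i/F_0$. So $R$ increases from $R(0)=1$. The identity
\begin{equation}\label{rec}
(\alpha+i)c_i-(i+1)c_{i+1}=\nu c_iu_i
\end{equation}
says that $\alpha F_0-(1-X)F_0'=\nu F_1$, that is, $-\frac{d}{dX}\log\omega=\frac{\nu R}{1-X}$. This proves the assertions on $\omega$. By monotonicity of $R$ and Bernoulli's inequality, it also gives
\[
\omega^{1/\nu}\ge(1-X)^{R}\ge1-RX\ge1-R^2X.
\]
By \eqref{series}, the degree one part of $J_\xi^{1/q}$ has squared $H^*$ norm $\frac\beta\alpha D(\int x_1J_\xi^{1/q})^2=2\nu\omega^2R^2X$. Therefore
\[
\norm{B}_*^2\le\chi(\omega):=1-\omega^2-2\nu\omega^2(1-\omega^{1/\nu}).
\]
Now $\chi(1)=\chi'(1)=0$, and $\chi''(\omega)=2(1+2\nu)\big((1+\frac1\nu)\omega^{1/\nu}-1\big)\le2\kappa^2$ on $(0,1]$. Hence $\chi(\omega)\le\kappa^2(1-\omega)^2$.
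\end{proof}

The variations of $E$ are described by
\[
V_i=\int x_i\,g\,Kg,\qquad\Lambda=\sum_{i=1}^DE(x_ig)-(p-1)E(g).
\]
The positivity of $\Lambda$ is the key inequality of \cite{fl}. We need its exact size, and a bound for $V=(V_i)$.

\begin{lem}\label{energy}\emph{(Variation of the energy)}
Put $a_0=0$ and $a_j=\frac{j(j+n)(2j+n)}{(j+\beta)(j-1+\alpha)}$ for $j\ge1$. Then
\begin{equation}\label{Lam}
\Lambda=(2-p)\sum_{j,k}\frac{a_j+a_k}{2(j+k+n)}\,e_{j,k}\ge\frac{2-p}DE_+.
\end{equation}
If $\int xg=0$, then
\begin{equation}\label{V}
(2-p)|V|^2\le2E_+\Lambda.
\end{equation}
\end{lem}
\begin{proof}
By continuity we may assume that $g$ is a polynomial. For $Y\in\ca{H}_{j,k}$ and $1\le l\le N$, we have $\zeta_lY\in\ca{H}_{j+1,k}\oplus\ca{H}_{j,k-1}$, and the second component is $Z_lY=(j+k+n)^{-1}\partial Y/\partial\bar\zeta_l$. Euler's identity and $\sum|\zeta_l|^2=1$ give
\begin{equation}\label{weights}
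\sum_l|Z_lY|_2^2=\frac{k}{j+k+n}|Y|_2^2,\qquad\sum_l|\zeta_lY-Z_lY|_2^2=\frac{j+n}{j+k+n}|Y|_2^2.
\end{equation}
As $g$ is real, $\sum_iE(x_ig)$ is the quadratic form of $\sum_l\bar\zeta_lK\zeta_l$ at $g$. This operator commutes with $U(N)$, so it is a scalar on each $\ca{H}_{j,k}$. With $r_j=\frac{j+\alpha}{j+\beta}$, the scalar is
\[
\mu_{j,k}\,\frac{(j+n)r_j+k/r_{k-1}}{j+k+n},
\]
the term $k/r_{k-1}$ being absent if $k=0$. We have
\[
r_j-(p-1)=\frac{(2-p)j}{j+\beta},\qquad\frac1{r_{k-1}}-(p-1)=\frac{(2-p)(k+n)}{k-1+\alpha}.
\]
Inserting these and symmetrizing in $j,k$ gives the identity in \eqref{Lam}. The inequality follows from $a_j\ge j$.

Next, $|V|^2=\sum_l|\int\zeta_lgKg|^2$. Since $\overline{g_{j,k}}=g_{k,j}$, the terms that raise the degree can be relabeled as terms that lower it, and we get
\[
\int\zeta_l\,g\,Kg=\sum_{j\ge0,\,k\ge1}(\mu_{j,k}+\mu_{j,k-1})\int(Z_lg_{j,k})\,\overline{g_{j,k-1}}.
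\]
If $\int xg=0$, then $g_{0,1}=0$, so $g_{0,0}$ does not contribute. The Cauchy-Schwarz inequality and \eqref{weights} yield
\[
|V|^2\le E_+\sum_{j\ge0,\,k\ge1}\frac{a_k'\,e_{j,k}}{j+k+n},\qquad
a_k'=k\frac{(1+r_{k-1})^2}{r_{k-1}}=\frac{k(2k+n-1)^2}{(k-1+\alpha)(k-1+\beta)}.
\]
Because $\beta>\frac{n+1}2$, we have $\frac{k+\beta}{k-1+\beta}\le\frac{2k+n+1}{2k+n-1}$. Hence
\[
\frac{a_k'}{a_k}\le\frac{(2k+n-1)(2k+n+1)}{(k+n)(2k+n)}\le2,
\]
and \eqref{V} follows by symmetrizing again.
\end{proof}

\begin{lem}\label{distance}\emph{(Variation of the distance)}
Fix $y_0<1$ and $A<\infty$. Let $g$ be in nearest position, with $E=1$, $P\le A$ and $y:=\sqrt{\theta/\delta}\le y_0$. Then
\[
M\big((1+\e x_i)g\big)=M+M_i\e^2+O(|\e|^3)\qquad(\e\to0),
\]
where $M_i$ is bounded and the error is uniform in such $g$. Moreover,
\begin{equation}\label{Mi}
\sum_iM_i-(p-1)M\le\frac{9\Lambda}{5\sigma(1-y)}.
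\end{equation}
\end{lem}
\begin{proof}
Write $m=\int g=\sqrt{1-\theta}$. Since $\theta<\delta$, we have $\kappa\sqrt\theta\le my$. Lemma \ref{reach} gives
\begin{equation}\label{gap}
|\Phi_g-m\omega|\le my(1-\omega),\qquad\text{so}\qquad|\Phi_g|\le m-m(1-y)(1-\omega).
\end{equation}
Define traceless symmetric $D\times D$ matrices
\[
S=\frac Dm\int(g_{2,0}+g_{0,2})\,xx^{\mathsf T},\qquad T=\frac Dm\int g_{1,1}\,xx^{\mathsf T},\qquad L=S+T.
\]
Then $\int g\,xx^{\mathsf T}=\frac mD(I+L)$. The matrix $S$ anticommutes with the complex structure and $T$ commutes with it, so $\tr ST=0$. With $w=\xi\cdot\bar\zeta$ we have $\ip{\xi,x}^2=\frac12(\re w^2+|w|^2)$, whence
\[
\int g\re w^2=\frac mN\ip{S\xi,\xi},\qquad\int g|w|^2=\frac mN\ip{(I+T)\xi,\xi}.
\]
From $J_\xi^{1/q}=1+2\alpha\re w+\alpha(\alpha+1)\re w^2+\alpha^2|w|^2-\alpha|\xi|^2+O(|\xi|^3)$ we obtain
\begin{align*}
\Phi_g(\xi)&=m-m\nu\ip{(I-h)\xi,\xi}+O(|\xi|^3),&h&=\frac{(\alpha+1)S+\alpha T}\beta,\\
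\Phi_{x_ig}(\xi)&=\ip{v_i,\xi}+O(|\xi|^2),&v_i&=\text{$i$-th column of }\frac{2\alpha m}D(I+L).
\end{align*}
Letting $\xi\to0$ in \eqref{gap} shows that $h$ has operator norm at most $y$.

On the whole ball, $|\Phi_{x_ig}(\xi)|\le C|\xi|$ and $1-\omega\ge\min(1,\nu)|\xi|^2$. So \eqref{gap} gives $|\Phi_g+\e\Phi_{x_ig}|\le m-c|\xi|^2+C|\e||\xi|$, and the supremum of the left side is attained at some $\xi=O(\e)$. All constants here depend only on $n,s,y_0,A$. Maximizing the quadratic Taylor polynomial and squaring, we get the expansion, with $M_i=\frac1{2\nu}\ip{(I-h)^{-1}v_i,v_i}$. Thus
\[
\sum_iM_i=\frac{(p-1)M}D\tr\big[(I+L)(I-h)^{-1}(I+L)\big].
\]
Write $I+L=(I-h)+(L+h)$ and use $\tr L=\tr h=0$. This gives
\begin{equation}\label{trace}
\sum_iM_i-(p-1)M\le\frac1{1-y}\cdot\frac{(p-1)M}D\tr(L+h)^2.
\end{equation}
If $Y=\ip{Ux,x}$ with $U$ symmetric and traceless, then $\int Yxx^{\mathsf T}=\frac{2U}{D(D+2)}$ and $|Y|_2^2=\frac{2\tr U^2}{D(D+2)}$. Hence $M\tr S^2=\frac{2D}{D+2}|g_{2,0}+g_{0,2}|_2^2$ and $M\tr T^2=\frac{2D}{D+2}|g_{1,1}|_2^2$. Since $L+h=((N+1)S+NT)/\beta$,
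\[
\frac{(p-1)M}D\tr(L+h)^2=\frac{(N+1)(\beta+1)}{\beta^2(\alpha+1)}(e_{2,0}+e_{0,2})+\frac{N^2}{\alpha\beta(N+1)}e_{1,1}.
\]
On the other hand, \eqref{Lam} gives
\[
\Lambda\ge\frac{\sigma N}\beta\Big(\frac{N+3}{(\beta+2)(\alpha+1)}(e_{2,0}+e_{0,2})+\frac{N}{\alpha(\beta+1)}e_{1,1}\Big).
\]
The quotients of corresponding coefficients are $1/\sigma$ times
\begin{equation}\label{quot}
\frac{N+1}{N(N+3)}\cdot\frac{(\beta+1)(\beta+2)}\beta\qquad\text{and}\qquad\frac{\beta+1}{N+1}.
\end{equation}
The second is less than $1$. The first is convex in $\beta\in[1,N]$, and for $N\ge2$ it is largest at $\beta=N$. Its value there is $\frac{(N+1)^2(N+2)}{N^2(N+3)}$, which equals $\frac95$ for $N=2$ and is less than $\frac{16}9$ for $N\ge3$. So \eqref{trace} implies \eqref{Mi}.
\end{proof}

\subsection{Proof of the Refined Inequality}
Our penalty is the nondecreasing concave function
\[
G(\theta)=\frac{2\sigma}5\int_0^\theta\big(1-\sqrt{t/\delta}\big)_+^2\,dt.
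\]
It equals $\sigma\delta/15$ for $\theta\ge\delta$.

\begin{pro}\label{pen}\emph{(Penalized HLS)}
For all $0\not\equiv g\in L^p$, we have $P\ge E\,(1+G(\theta))$.
\end{pro}
\begin{proof}
Put $W(E,M)=E\,(1+G(1-M/E))$ and $\lambda=\inf_gP/W$. By \eqref{sharp}, $\lambda>0$. Suppose $\lambda<1$, and take a minimizing sequence $(g_l)$ with $E(g_l)=1$. It is bounded in $L^p$. We may assume $\theta(g_l)\to\theta$, and then $\theta>0$, since otherwise \eqref{sharp} would give $\lambda\ge1$.

For any $g$, put $\rho=|g|^p/|g|_p^p$, $b=\int x\rho$ and $g^\e=(1+\e x_i)g$. As $|x_i|\le1$, we have
\begin{equation}\label{PE}
\begin{split}
P(g^\e)&=P\Big(1+2\e b_i+\e^2\Big[(p-1)\int x_i^2\rho+(2-p)b_i^2\Big]+O(|\e|^3)\Big),\\
E(g^\e)&=E+2\e V_i+\e^2E(x_ig),
\end{split}
\end{equation}
uniformly in $g$. In each case below we normalize $g_l$ and pass to a subsequence along which the finitely many Taylor coefficients converge. The letters $P,M,b,V,\Lambda,M_i$ then denote the limits. No convergence of $g_l$ itself is needed. By \eqref{Lam}, $\Lambda\ge(2-p)\theta/D>0$.

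The function $\e\mapsto(P-\lambda W)(g_l^\e)$ is nonnegative, and its value at $0$ tends to zero. We let $l\to\infty$ first and $\e\to0$ afterwards. Since the cubic errors will be uniform, the limiting coefficient of $\e$ vanishes and that of $\e^2$ is nonnegative.

\emph{Case $\theta\ge\delta$.} Take $g_l$ centered. Since $m$ is Lipschitz on $L^p$, we have $\theta(g_l^\e)=\theta(g_l)+O(\e)$. Also $0\le G(\delta)-G(t)\le C(\delta-t)_+^3$. So
\[
W(g_l^\e)=(1+G(\delta))E(g_l^\e)+O(|\e|^3)+o_{l\to\infty}(1).
\]
Sum the second order conditions over $i$, using $b=0$ and $P=\lambda(1+G(\delta))$. This gives $p-1\ge p-1+\Lambda$, a contradiction.

\emph{Case $0<\theta<\delta$.} Take $g_l$ in nearest position, so that Lemma \ref{distance} applies for large $l$. The function $W$ is smooth near $(1,1-\theta)$. At this point
\[
W=1+G,\quad W_E=1+G+(1-\theta)G',\quad W_M=-G',\quad W_{EE}=(1-\theta)^2G'',
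\]
and $P=\lambda W$. By \eqref{PE} and Lemma \ref{distance}, the first order conditions are $Wb=W_EV$. The sum of the second order conditions is
\[
W\big(p-1+(2-p)|b|^2\big)\ge W_E(p-1+\Lambda)+W_M\sum_iM_i+2W_{EE}|V|^2.
\]
Since $W=W_E+MW_M$, this can be written as
\begin{equation}\label{second}
W_E\Lambda\le G'\Big(\sum_iM_i-(p-1)M\Big)-2W_{EE}|V|^2+(2-p)\frac{W_E^2}W|V|^2.
\end{equation}
With $y=\sqrt{\theta/\delta}\in(0,1)$, we have $G'=\frac{2\sigma}5(1-y)^2$ and $-\theta G''=\frac{2\sigma}5y(1-y)$. Use \eqref{Mi}, \eqref{V} with $E_+=\theta$, and $2-p\ge\sigma$. The three terms on the right of \eqref{second} are then at most
\[
\frac{18}{25}(1-y)\Lambda,\qquad\frac85y(1-y)\Lambda,\qquad2\theta\frac{W_E^2}W\Lambda.
\]
Divide by $W_E\Lambda$, and note that $W_E\ge1$, $W_E/W\le1+\frac25(1-y)^2$ and $\theta\le y^2/3$. We find
\begin{align*}
1&\le\frac{18}{25}(1-y)+\frac85y(1-y)+\frac23y^2+\frac4{15}y^2(1-y)^2\\
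&\le\frac{18}{25}+\Big(\frac{22}{25}y-\frac{14}{15}y^2\Big)+\frac1{60}<0.72+0.21+0.02<1,
\end{align*}
again a contradiction.
\end{proof}

By concavity, $G(\theta)\ge\sigma\delta\theta/15$. This has the desired order unless $\alpha$ is small, and the next estimate covers that range.

\begin{pro}\label{small}\emph{(Estimate for $s$ close to $Q$)}
If $\alpha<\gamma\le\frac12$ and $\gamma<\frac N2$, then
\[
2E\le M+(2C_\gamma)^{\alpha/\gamma}P.
\]
\end{pro}
\begin{proof}
We may assume that $g$ is centered and $P=1$. Let $\rho=|g|^p$ and $w=\zeta\cdot\bar\eta$. A prime denotes evaluation at $\eta$ instead of $\zeta$. Split $\iint|gg'||1-w|^{-2\alpha}=I_++I_-$, where
\[
I_\pm=\iint\frac{|gg'|}{|1-w|^{2\alpha}}\,\frac{1\pm\re w}2.
\]
Where $\rho\rho'>0$, put $Y=(\rho\rho')^{-1/N}|1-w|^{-2}$, so that $|gg'||1-w|^{-2\alpha}=\rho\rho'Y^\alpha$. The sharp HLS inequality with $\gamma$ in place of $\alpha$, applied to $\rho^{1-\gamma/N}$, gives $\iint\rho\rho'Y^\gamma\le C_\gamma$. Centering gives $\iint\rho\rho'\frac{1+\re w}2=\frac12$. By H\"older's inequality and $0\le\frac{1+\re w}2\le1$,
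\[
I_+\le2^{-(1-\alpha/\gamma)}C_\gamma^{\alpha/\gamma}=\tfrac12(2C_\gamma)^{\alpha/\gamma}.
\]
Next, $|1-w|^{-2\alpha}(1-\re w)\le(1-\re w)^{1-2\alpha}\le1-(1-2\alpha)\re w$. The kernel $\re w$ is positive semidefinite, so $I_-\le\frac12|g|_1^2$.

It remains to account for the sign of $g=g_+-g_-$. Since $|1-w|^{-2\alpha}\ge4^{-\alpha}\ge\frac12$,
\[
E\le C_\alpha E\le I_++I_--2|g_+|_1|g_-|_1\le\tfrac12(2C_\gamma)^{\alpha/\gamma}+\tfrac12\Big(\int g\Big)^2.
\]
Finally $(\int g)^2\le M$.
\end{proof}

\emph{Proof of Theorem \ref{t-ref}.}
We must show $P/E\ge1+\sigma\theta/99$. Put $\alpha_0=\frac13$, $\gamma=\frac12$ and $\theta_0=\min(1,\alpha/\alpha_0)$. For fixed $N$, both $\nu=2\alpha(N-\alpha)/D$ and $\delta$ are increasing concave functions of $\alpha\in[0,N/2]$ that vanish at $0$. At $\alpha_0$ we have $\nu\ge\frac5{18}$, hence $\delta\ge\frac{15}{99}$. Thus $\delta\ge\frac{15}{99}\theta_0$ for every $\alpha$. Also $\delta<\min(1,\alpha)\le\theta_0$, so
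\[
G(\theta_0)=\frac{\sigma\delta}{15}\ge\frac{\sigma\theta_0}{99}.
\]
If $\theta\le\theta_0$, the claim follows from Proposition \ref{pen} and the concavity of $G$.

If $\theta>\theta_0$, then $\alpha<\alpha_0\theta$. The series for $C_\gamma$ decreases with $N$, so $C_{1/2}\le{}_2F_1(\frac12,\frac12;2;1)=4/\pi$. Hence $(2C_\gamma)^{\alpha_0/\gamma}\le(8/\pi)^{2/3}<1.9$, and $(2C_\gamma)^{\alpha/\gamma}\le1.9^\theta\le1+0.9\,\theta$. Proposition \ref{small} gives
\[
\frac PE\ge\frac{1+\theta}{1+0.9\,\theta}\ge1+\frac\theta{19},
\]
which is more than we need.\qed

\subsection{Proof of FS and HLS Stability}
\emph{Proof of Theorem \ref{t-fs}.}
We pass to the dual inequality by completing a square, as in \cite{dj,lz,car}. For $f\not\equiv0$, let $g=|f|_q^{2-q}|f|^{q-2}f$, so that $|g|_p^2=\int fg=|f|_q^2$. With $c=\sigma/99$, \eqref{ref} and \eqref{EM} give
\begin{align*}
\norm{f}_*^2-|f|_q^2&=\norm{f-Kg}_*^2+P-E\\
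&\ge\norm{f-Kg}_*^2+c\dist^2(Kg,\ca{M}_*)\ge\frac c{1+c}\dist^2(f,\ca{M}_*).
\end{align*}
The last step uses $a^2+cb^2\ge\frac c{1+c}(a+b)^2$. Since $\frac c{1+c}\ge\frac\sigma{100}$, the lower bound follows.

For the upper bound, take $\varphi=\re\zeta_1^2$ and $f=1+\e\varphi=K(1+\e\varphi/\mu_{2,0})$. For small $\e$, Lemma \ref{reach} gives $m(1+\e\varphi/\mu_{2,0})=1$, so $\dist^2(f,\ca{M}_*)=\e^2|\varphi|_2^2/\mu_{2,0}$. The deficit is $\e^2(\mu_{2,0}^{-1}-q+1)|\varphi|_2^2+O(\e^3)$. The quotient therefore tends to $1-\frac{\alpha+1}{\beta+1}=\frac{2s}{Q+4+s}$.\qed

\medskip
\emph{Proof of Theorem \ref{t-hls}.}
Rearranging \eqref{ref} gives $P-E\ge\frac c{1+c}(P-M)\ge\frac\sigma{100}(P-M)$. We use a special case of the convexity inequality of Ricard and Xu \cite{rx}: on a probability space, for $1<p\le2$,
\[
|g|_p^2\ge\Big(\int g\Big)^2+(p-1)\Big|g-\int g\Big|_p^2.
\]
For $g$ in nearest position this gives $P-M\ge(p-1)\dist_p^2(g,\ca{M}_{-*})$. As $p-1=\frac{Q-s}{Q+s}$, the lower bound follows.

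For the upper bound, take $g=1+\e\varphi$ with $\varphi$ as above and $\e\downarrow0$. Then
\[
P-E=\e^2(p-1)\frac{2s}{Q+4+s}|\varphi|_2^2+O(\e^3).
\]
In computing $\dist_p$ we need only consider $u=aJ_\xi^{1/p}$ with $|u-1|_p=O(\e)$. For these, $|a|\to1$ and $\int u=a\omega(\xi)\to1$, so $a\to1$ and $\xi\to0$. Then $O(\e)=\int xu=a\big(\frac{2\beta}D\xi+O(|\xi|^2)\big)$ forces $\xi=O(\e)$. So $u$ is affine in $x$ up to $O(\e^2)$.

The function $\operatorname{sign}\varphi$ is even under $\zeta\mapsto-\zeta$ and odd under $\zeta\mapsto i\zeta$, so it is orthogonal to affine functions. Testing against it gives $|g-u|_p\ge\e|\varphi|_1-O(\e^2)$. Since $|\varphi|_2^2=\frac1{N(N+1)}$ and $|\varphi|_1=\frac2{\pi N}$, the best constant is at most $\frac{\pi^2}2(p-1)\sigma<5(p-1)\sigma$.\qed

\subsection{Proof of the Euclidean and Limit Cases}
\emph{Proof of Theorem \ref{t-euc}.}
By stereographic projection we work on $\bb{S}^d\subset\bb{R}^D$, now with $Q=d$, $N=d/2$ and $D=d+1$. Keep the definitions of $\alpha,\beta,\sigma,p,q,\nu,\delta,\kappa$, and read \eqref{jac} and \eqref{K} with the real scalar product. Put $\tilde\alpha=2\alpha$ and $\tilde\beta=2\beta$. On harmonics of degree $j$, the operator $K$ has the eigenvalue $\mu_j=(\tilde\alpha)_j/(\tilde\beta)_j$. The inequalities \eqref{sharp}, the conformal actions and the centering hold as before \cite{lieb,fl2}. Let $e_j=\mu_j|g_j|_2^2$. We check the three lemmas.

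In Lemma \ref{reach}, the moments $\int x_1^{2i}=(\frac12)_i/(\frac D2)_i$ give \eqref{series} with
\[
c_i=\frac{(\alpha)_i(\alpha+\frac12)_i}{i!\,(D/2)_i}
\]
and the same $u_i$. These coefficients satisfy \eqref{rec}, and the rest of the proof is unchanged. Note also that $C_\alpha=\sum c_i$ is at least $1$ and decreases with $d$.

In Lemma \ref{energy}, put $n=d-1$, and define $r_j,a_j,a_j'$ with $\tilde\alpha,\tilde\beta$ in place of $\alpha,\beta$. For $Y$ of degree $j$, the component of $x_iY$ of degree $j-1$ is $\partial_iY/(2j+n)$. The weights in \eqref{weights} become $\frac j{2j+n}$ and $\frac{j+n}{2j+n}$. Since $\tilde\alpha+\tilde\beta=n+1$, the same computations give
\[
\Lambda=(2-p)\sum_{j\ge1}\frac{a_je_j}{2j+n},\qquad\text{and}\qquad|V|^2\le E_+\sum_{j\ge1}\frac{a_j'e_j}{2j+n}\quad\text{if }\int xg=0.
\]
Again $a_j\ge j$ and $a_j'\le2a_j$, so $\Lambda\ge(2-p)E_+/D$ and \eqref{V} hold.

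In Lemma \ref{distance}, we now have $L=\frac Dm\int g_2\,xx^{\mathsf T}$ and $h=\frac{\tilde\alpha+1}{\tilde\beta}L$, and \eqref{trace} is unchanged. Here $L+h=\frac{d+1}{\tilde\beta}L$ and $M\tr L^2=\frac{2D}{D+2}|g_2|_2^2$. Hence
\[
\frac{(p-1)M}D\tr(L+h)^2=\frac{2(d+1)^2(\tilde\beta+1)\,e_2}{\tilde\beta^2(d+3)(\tilde\alpha+1)},\qquad
\Lambda\ge\frac{\sigma d}{\tilde\beta}\cdot\frac{2(d+1)\,e_2}{(\tilde\beta+2)(\tilde\alpha+1)}.
\]
The quotient of the coefficients is $1/\sigma$ times the first expression in \eqref{quot}, with $(d,\tilde\beta)$ in place of $(N,\beta)$. As $d\ge2$ and $1<\tilde\beta<d$, we get \eqref{Mi}.

Propositions \ref{pen} and \ref{small} now hold with the same proofs. In the proof of Theorem \ref{t-ref}, take $\alpha_0=\frac17$ and $\gamma=\frac14$. At $\alpha_0$ we have $\nu\ge\frac4{49}$, so $\delta\ge\frac4{61}>\frac{15}{229}$. Also $C_{1/4}\le\frac12\int_{-1}^1(1-t)^{-1/2}dt=\sqrt2$, so $(2C_\gamma)^{\alpha_0/\gamma}\le2^{6/7}<1.9$. This proves \eqref{ref} with $229$ in place of $99$. The two lower bounds, with $230$, follow as in the previous subsection.\qed

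\medskip
\emph{Proof of Theorem \ref{t-log}.}
First let $f$ be a polynomial. Since $q=2/(1-\sigma)$, the quotient $(\norm{f}_*^2-|f|_q^2)/\sigma$ tends to the left side of \eqref{log} as $\sigma\to0$. Moreover,
\[
\dist^2(f,\ca{M}_*)=\norm{f}_*^2-\sup_{|\xi|<1}\Big(\int fJ_\xi^{1/p}\Big)^2.
\]
For $\frac12\le t\le\frac34$ we have $|\partial_tJ_\xi^t|\le C(1+J_\xi)$, and $\int J_\xi=1$. So $\int fJ_\xi^{1/p}\to\int fJ_\xi^{1/2}$ uniformly in $\xi$, and the squared distance tends to the infimum in \eqref{log}. Theorem \ref{t-fs} thus gives \eqref{log} for polynomials.

For general $f$, apply this to the truncations of its harmonic expansion. The quadratic form, the $L^2$ norm and the right side converge. Since $f^2\log f^2\ge-1/e$, Fatou's lemma along an almost everywhere convergent subsequence completes the proof.\qed

\begin{thebibliography}{DEFFL25}
\bibitem[Aub79]{au} T. Aubin, \emph{Meilleures constantes dans le th\'eor\`eme d'inclusion de Sobolev et un th\'eor\`eme de Fredholm non lin\'eaire pour la transformation conforme de la courbure scalaire}, J. Funct. Anal. 32 (1979).
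\bibitem[BE91]{be} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).
\bibitem[BFM13]{bfm} T. Branson, L. Fontana and C. Morpurgo, \emph{Moser-Trudinger and Beckner-Onofri's inequalities on the CR sphere}, Ann. of Math. 177 (2013).
\bibitem[BL85]{bl} H. Brezis and E. H. Lieb, \emph{Sobolev inequalities with remainder terms}, J. Funct. Anal. 62 (1985).
\bibitem[Car17]{car} E. Carlen, \emph{Duality and stability for functional inequalities}, Ann. Fac. Sci. Toulouse Math. 26 (2017).
\bibitem[CFW13]{cfw} S. Chen, R. L. Frank and T. Weth, \emph{Remainder terms in the fractional Sobolev inequality}, Indiana Univ. Math. J. 62 (2013).
\bibitem[CL26]{cl} L. Chen and G. Lu, \emph{Sharp Moser-Onofri inequality on the CR sphere under zero-moment constraints and its application to the stability of the CR Moser-Onofri inequality}, arXiv:2610.29877.
\bibitem[CLT24]{clt2} L. Chen, G. Lu and H. Tang, \emph{Optimal stability of Hardy-Littlewood-Sobolev and Sobolev inequalities of arbitrary orders with dimension-dependent constants}, arXiv:2405.17727.
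\bibitem[CLT25]{clt1} L. Chen, G. Lu and H. Tang, \emph{Optimal asymptotic lower bound for stability of fractional Sobolev inequality and the global stability of log-Sobolev inequality on the sphere}, Adv. Math. (2025).
\bibitem[CLTW25]{cltw} L. Chen, G. Lu, H. Tang and B. Wang, \emph{Asymptotically sharp stability of Sobolev inequalities on the Heisenberg group with dimension-dependent constants}, arXiv:2507.12725.
\bibitem[DEFFL25]{deffl} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank and M. Loss, \emph{Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence}, Camb. J. Math. 13 (2025).
\bibitem[DJ14]{dj} J. Dolbeault and G. Jankowiak, \emph{Sobolev and Hardy-Littlewood-Sobolev inequalities}, J. Differential Equations 257 (2014).
\bibitem[FL12a]{fl} R. L. Frank and E. H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. 176 (2012).
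\bibitem[FL12b]{fl2} R. L. Frank and E. H. Lieb, \emph{A new, rearrangement-free proof of the sharp Hardy-Littlewood-Sobolev inequality}, in Spectral Theory, Function Spaces and Inequalities, Birkh\"auser, 2012.
\bibitem[GLWY26]{glwy} C. Gui, T. Li, J. Wei and Z. Ye, \emph{A positive answer to the generalized Chang-Yang conjecture on $\bb{S}^N$}, arXiv:2608.13497.
\bibitem[K\"on23]{ko} T. K\"onig, \emph{On the sharp constant in the Bianchi-Egnell stability inequality}, Bull. Lond. Math. Soc. 55 (2023).
\bibitem[Lie83]{lieb} E. H. Lieb, \emph{Sharp constants in the Hardy-Littlewood-Sobolev and related inequalities}, Ann. of Math. 118 (1983).
\bibitem[Loi05]{lo} A. Loiudice, \emph{Improved Sobolev inequalities on the Heisenberg group}, Nonlinear Anal. 62 (2005).
\bibitem[LZ15]{lz} H. Liu and A. Zhang, \emph{Remainder terms for several inequalities on some groups of Heisenberg-type}, Sci. China Math. 58 (2015).
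\bibitem[RX16]{rx} \'E. Ricard and Q. Xu, \emph{A noncommutative martingale convexity inequality}, Ann. Probab. 44 (2016).
\end{thebibliography}
\end{document}
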